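\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{lemm}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{ques}[equation]{Question}

\newcommand\KK{\mathcal K}
\newcommand\HH{\mathcal H}
\newcommand\JJ{\mathcal J}
\newcommand\LL{\mathcal L}
\newcommand\xx{\mathbf x}
\newcommand\yy{\mathbf y}
\newcommand\Sh{\widehat S}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\eps{\varepsilon}
\newcommand\inv{^{-1}}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\title[Isoperimetric inequality for Artin--Tits groups]{A polynomial isoperimetric inequality\\ for all Artin--Tits groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every Artin--Tits group of finite rank satisfies a polynomial isoperimetric inequality whose exponent does not depend on the group: a word of length~$n$ that represents~$1$ bounds a van Kampen diagram with $O(n^{10})$ cells. When the Coxeter diagram has no affine subdiagram with at least three vertices, the bound is quadratic and the conjugacy problem is solvable. The proof attaches a centre to every finitely supported measure on the group, by minimizing a weighted count of generators in complexes over a zigzag algebra. Centres depend on the measure in a Lipschitz way, except along affine parabolic subgroups.
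\end{abstract}

\maketitle

\section{Introduction}

A Coxeter matrix $(m_{st})$ on a finite set~$S$ determines an Artin--Tits group~$A$, generated by~$S$ with a relation $sts\cdots=tst\cdots$, with $m_{st}$ letters on each side, whenever $m_{st}$ is finite. The \emph{Dehn function} of~$A$ counts how many relations are needed to trivialize a word of length at most~$n$ that represents~$1$. It is expected to be at most quadratic. This is known in spherical type (K.\,Tatsuoka~\cite{Tat}, R.\,Charney~\cite{Cha}), in dimension two and in type~FC (J.\,Huang--D.\,Osajda~\cite{HO1,HO2}), in the absence of subdiagrams $\mathrm A_3$ and~$\mathrm B_3$~\cite{BCH}, and for the groups studied by T.\,Haettel and J.\,Huang in~\cite{HaH}; see also~\cite{Juh}.

For the general case, P.\,Dehornoy proposed multifraction reduction~\cite{Deh}. His conjectures would solve the word problem and would provide van Kampen diagrams of a prescribed shape. The bound he proved on the number of reduction steps is a tower of exponentials, whereas his experiments pointed to a quadratic one \cite[Sections~3.3 and~6.4]{Deh}. Recently, the $K(\pi,1)$ conjecture and the decidability of the word problem were established for all Artin--Tits groups in two preprints by OpenAI~\cite{O1,O2}, with no bound on the complexity. A third one~\cite{O3} shows that an Artin--Tits group need not be CAT(0), which closes the most familiar route to an isoperimetric inequality. To our knowledge, no explicit bound on the Dehn function of a general Artin--Tits group has been given. Our main result is:

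\begin{thmA}
For every Artin--Tits group~$A$ of finite rank, there is a constant~$C$ such that every word of length~$n$ that represents~$1$ in~$A$ bounds a van Kampen diagram with at most $Cn^{10}$ cells.
\end{thmA}

We do not reach the exponent~$2$ in general, and the loss has a single cause. Call a subset of~$S$ \emph{affine} if it has at least three elements and generates an irreducible Euclidean Coxeter group. Our diagram is a grid of $O(n^2)$ triangles, each of which lies in a product of spherical and affine parabolic subgroups, and only the affine factors can be large. When they are absent, we obtain more:

\begin{thmB}
If $S$ has no affine subset, then the Dehn function of~$A$ is at most quadratic and the conjugacy problem of~$A$ is solvable.
\end{thmB}

The idea is as follows. The group acts on complexes over a zigzag algebra, and each complex splits into layers. Fix a large number~$q$, and count a generator of the $j$th layer with weight~$q^j$. In this way, each element of~$A$, and then by linearity each finitely supported measure on~$A$, defines a positive vector-valued function on~$A$. These functions form a convex cone, in which loops are easy to fill for the logarithmic distance. We return from the cone to the group by sending a function to a place where it is almost minimal. The work consists in showing that this place is essentially unique and moves slowly.

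The action comes from~\cite{KS,HK,HeL}. Frames, layers, and the comparison of multiplicities with harmonic vectors are the method of~\cite{O1,O2}, where heights compare the highest layer first; we also use a stabilizer theorem of~\cite{O2}, for spherical and affine types. The new ingredients are the finite weight~$q$, which makes the functions of neighbouring elements comparable, and an inequality (Proposition~\ref{P:Main}) that controls the resulting interaction between layers. The scheme is inspired by Kerckhoff's lines of minima~\cite{Ker}, and by Young's reduction of filling problems in $\mathrm{SL}_n(\mathbb Z)$ to parabolic subgroups~\cite{You}. The conjectures of~\cite{Deh} are neither used nor decided.

Section~\ref{S:Layers} collects what we need about complexes. The main inequality is proved in Section~\ref{S:Ineq}, and it is used in Section~\ref{S:Centres} to construct centres. Section~\ref{S:Affine} treats affine types by Garside theory. Theorems~A and~B are deduced in Section~\ref{S:Fill}, which ends with two questions.

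\section{Complexes and their layers}\label{S:Layers}

In this preliminary section, we fix notation, recall the action of~$A$ on complexes, and draw a few consequences of known results.

\subsection{Diagrams and vectors}

We write $W$ for the Coxeter group, $|g|$ for the word length of~$g$ in~$A$, and $\ell(g)$ for its exponent sum. For $I\subseteq S$, the subgroup~$A_I$ generated by~$I$ is the Artin--Tits group of the submatrix, and we have $A_I\cap A_J=A_{I\cap J}$~\cite{vdL}. A geodesic word for an element of~$A_I$ only contains letters of~$I^{\pm1}$~\cite{ChP}. The set~$I$ is \emph{spherical} if $W_I$ is finite. In this case, an element of~$W_I$ is identified with its positive lift, and $\Delta_I$ is the lift of the longest element.

For each $s$ in~$S$, add two vertices $s'$ and~$s''$, called \emph{frames}, each joined to~$s$ only, by an edge labelled~$3$. Let $\Sh=S\sqcup S'\sqcup S''$. For $i\ne j$ in~$\Sh$, put $e_{ij}=2\cos(\pi/m_{ij})$ if $m_{ij}$ is finite and $e_{ij}=3$ otherwise; put $e_{ii}=0$. Adjacency means $e_{ij}>0$, and $\partial I$ is the set of vertices of $\Sh\setminus I$ adjacent to~$I$. For $v,z$ in~$\mathbb R^{\Sh}$, put
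$$\mu_i(v)=\sum_j e_{ij}v_j-2v_i,\qquad [v,z]=\sum_i\mu_i(v)z_i,\qquad |v|_I=\sum_{i\in I}|v_i|.$$
The form $[\,,]$ is symmetric. The group~$W$ acts on vectors, $s$ adding $\mu_s(v)$ to the coordinate~$v_s$. We say that $v$ is \emph{subharmonic} on~$I$ if $\mu_s(v)\ge0$ holds for every~$s$ in~$I$.

Call $I\subseteq S$ \emph{semidefinite} if each of its components is spherical or affine. By the classification of Coxeter groups, this means that the matrix $e_I=(e_{st})_{s,t\in I}$ has spectral radius at most~$2$. The radius is less than~$2$ exactly when $I$ is spherical, and then $(2-e_I)\inv$ has nonnegative entries. A proper subset of an affine set is spherical.

The letters $C$ and~$c$ denote positive constants that depend only on the Coxeter matrix and may change from line to line.

\subsection{The action on complexes}

We use the zigzag algebra of Heng and Licata~\cite{HeL}, in the version of \cite[Section~2]{O2}, for the diagram~$\Sh$. The only change is that an edge labelled~$\infty$ carries three copies of the unit object instead of two. This is harmless, as no braid relation involves such an edge.

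The construction provides a finite set of labels~$L$ with weights $\omega_L>0$, which we normalize by $\sum\omega_L^2=1$, and a graded symmetric $\mathbb C$-algebra $Z=Z^0\oplus Z^1\oplus Z^2$. Its indecomposable projectives~$P_\alpha$ are indexed by the pairs $\alpha=(i,L)$ with $i$ in~$\Sh$, and $i$ is the \emph{colour} of~$\alpha$. The morphisms $P_\alpha\to P_\beta$ of degree~$0$, and those of degree~$2$, form a line for $\alpha=\beta$ and vanish otherwise. Those of degree~$1$ form a space of dimension $e_{\alpha\beta}=e_{\beta\alpha}$, with
$$\sum\nolimits_{L'}e_{(i,L),(j,L')}\,\omega_{L'}=e_{ij}\,\omega_L.$$
On an edge labelled~$3$, we have $e_{(i,L),(j,L')}=\delta_{LL'}$. We identify $v\in\mathbb R^{\Sh}$ with the vector $(\omega_Lv_i)_{(i,L)}$, and call such vectors \emph{folded}. The definitions of $\mu$, of $[\,,]$, and of the $W$-action extend compatibly to all vectors indexed by pairs. So does that of $|\cdot|_I$, up to a constant factor.

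Let $\KK$ be the homotopy category of bounded complexes of finitely generated graded projective $Z$-modules. Every object~$E$ has a minimal representative. The \emph{level} of one of its generators is the sum of its cochain and internal degrees. Components of degree~$1$ of the differential preserve the level, and those of degree~$2$ lower it by one. Levels thus define a bounded t-structure $(\KK^{\le0},\KK^{\ge0})$, whose heart~$\HH$ consists of the linear complexes. The $j$th cohomology object of~$E$ is its $j$th \emph{layer}, denoted by~$E^j$. The vector $\dim E^j$ counts the generators of level~$j$, and it is subadditive in exact triangles. We say that $E$ is \emph{supported on}~$I$ if all its generators have their colour in~$I$.

We disregard the simultaneous shifts of the two degrees that preserve levels. Accordingly, $\Hom^k(E,F)$ is the sum of $\Hom(E,F[k])$ over all these shifts, and $h^k(E,F)$ is its dimension. The simple objects of~$\HH$ are the~$P_\alpha$. As $Z$ is symmetric, we have $h^k(E,F)=h^{2-k}(F,E)$.

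The Hom complex of two minimal complexes has three columns, according to the degree in~$Z$. For $M,M'$ in~$\HH$ with dimension vectors $m,m'$, it follows that $h^p=h^p(M,M')$ vanishes unless $p\in\{0,1,2\}$, and that
\begin{equation}\label{E:Euler}
h^0,h^2\le\sum_\alpha m_\alpha m'_\alpha,\qquad [m,m']\le h^1\le\sum_{\alpha,\beta}e_{\alpha\beta}m_\alpha m'_\beta.
\end{equation}
For arbitrary objects, filtering by columns gives a spectral sequence
\begin{equation}\label{E:SS}
\bigoplus_{i,j}\Hom^p(E^j,F^i)\ \Longrightarrow\ \Hom^{p+i-j}(E,F).
\end{equation}
Its only differential maps $\Hom^0(E^j,F^i)$ to $\Hom^2(E^{j+1},F^i)\oplus\Hom^2(E^j,F^{i-1})$. Hence the column $p=1$ survives entirely, an observation familiar for sheaves on surfaces~\cite{BrM}. In the column $p=0$, the surviving families are those induced by morphisms from~$E$ to shifts of~$F$.

The group~$A$ acts on~$\KK$, up to isomorphism, by exact autoequivalences. The generator~$s$ acts by the product of the spherical twists of colour~$s$, so there is a triangle
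\begin{equation}\label{E:Twist}
E\longrightarrow sE\longrightarrow\bigoplus_{\alpha\text{ of colour }s}\ \bigoplus_k P_\alpha[1-k]^{\oplus h^k(P_\alpha,E)},
\end{equation}
and $sP_\alpha\cong P_\alpha[-1]$ holds for $\alpha$ of colour~$s$. In particular, $s$ does not change the generators of the other colours, and $A$ acts on the classes $\sum(-1)^j\dim E^j$ through~$W$. Testing on simple objects shows that positive elements preserve~$\KK^{\ge0}$. So their inverses preserve~$\KK^{\le0}$.

A \emph{weighted object} is a finite formal sum of objects with positive real coefficients. Constructions are applied to each summand, and numerical invariants are extended linearly. For $i$ in~$\Sh$, put $P_i=\sum_L\omega_LP_{(i,L)}$. We shall use three known facts.

\begin{prop}\label{P:Known}
{\rm(i) \cite[Section~2]{O2}} For $g$ in~$A$ and $i$ in~$\Sh$, every vector $\dim(gP_i)^j$ is folded.

{\rm(ii) \cite[Proposition~3.1]{BrT}, \cite{LiQ}} Assume that $I$ is spherical, and let $P$ be the sum of the~$P_\alpha$ with colour in~$I$. Then $\Delta_IP$ lies in~$\KK^{\le1}$. If $g\in A_I$ is positive and $gP$ lies in~$\KK^{\le k}$, we have $\ell(g)\le k\,\ell(\Delta_I)$.

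{\rm(iii) \cite[stated in Section~1.2]{O2}} Assume that $T$ is semidefinite, $t\in T$, and $g\in A_T$. If $gP_{(t'',L)}\cong P_{(t'',L)}$ holds for every~$L$, then $g$ lies in $A_{T\setminus\{t\}}$.
\end{prop}

Point~(i) holds because tensoring labels on the right commutes with the action, and $\sum_L\omega_L[D\otimes L:L']$ is proportional to~$\omega_{L'}$ for each label~$D$. Point~(ii) is the ADE statement that the highest level of~$gP$ is the number of Garside factors of~$g$. It applies because the pairs with colour in~$I$ form a union of ADE diagrams, whose Garside element is the image of~$\Delta_I$ \cite[Section~2]{O2}. Point~(iii) is the stabilizer theorem of~\cite{O2} for the group~$A_T$: on the colours $T\cup\{t''\}$, our algebra is a product of copies of the one used there.

\subsection{First consequences}

\begin{lemm}\label{L:Sph}
Assume that $I$ is spherical. Let $\Delta=\Delta_I$, and let $M$ lie in~$\HH$.

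{\rm(i)} For some permutation~$*$ of the pairs with colour in~$I$, we have $\Delta P_\alpha\cong P_{\alpha^*}[-1]$.

{\rm(ii)} For $w$ in~$W_I$, the object $w\inv M$ has levels $-1$ and~$0$ only. It lies in~$\HH$ if no nonzero subobject of~$M$ is supported on~$I$.

{\rm(iii)} If $M$ is supported on~$I$, we have $|\dim M|_I\le C\sum_\alpha h^0(P_\alpha,M)$.
\end{lemm}

\begin{proof}
(i) The colour of~$\alpha$ right divides~$\Delta$, so $\Delta P_\alpha$ lies in~$\KK^{\ge1}$. It lies in~$\KK^{\le1}$ by Proposition~\ref{P:Known}(ii), and its class is the opposite of a simple root.

(ii) The object $\Delta\inv M$ lies in~$\KK^{\le0}$, and its negative layers are supported on~$I$. If its lowest level is $-k<0$, there is a nonzero morphism $P_\alpha[k]\to\Delta\inv M$ with $\alpha$ of colour in~$I$, hence a nonzero morphism $P_{\alpha^*}[k-1]\to M$. This forces $k=1$, and $P_{\alpha^*}$ is then a subobject of~$M$. For a general~$w$, write $\Delta=ww'$ with $w'$ positive. Then $w\inv M=w'\Delta\inv M$ satisfies the same lower bound on levels as $\Delta\inv M$, and it lies in~$\KK^{\le0}$.

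(iii) Let $\alpha=(s,L)$ with $s$ in~$I$, and put $F=P_{(s',L)}$. By~(ii), $\Delta\inv F$ lies in~$\HH$. By~\eqref{E:Twist}, it maps onto~$F$, with a kernel~$K$ supported on~$I$. We deduce
$$\dim_\alpha M=h^1(F,M)\le h^0(K,M)+h^1(\Delta\inv F,M).$$
The last term equals $h^0(F,\Delta M[1])$, and it is zero because, by~(i), $\Delta M[1]$ lies in~$\HH$ and is supported on~$I$. The first term is at most $\sum_\beta\dim_\beta K\cdot h^0(P_\beta,M)$.
\end{proof}

\begin{lemm}\label{L:Frame}
Assume that $T$ is semidefinite.

{\rm(i)} If $t\in T$ and $g\in A_T\setminus A_{T\setminus\{t\}}$, then some $gP_{(t'',L)}$ has a generator of colour~$t$ and level~$0$.

{\rm(ii)} For every~$K$, only finitely many $g$ in~$A_T$ are such that each $gP_{(t'',L)}$ with $t\in T$ has at most $K$ generators.
\end{lemm}

\begin{proof}
The minimal complex $E=gP_{(t'',L)}$ is indecomposable, and it has exactly one frame generator, in bidegree~$(0,0)$. The differential can only join this generator to generators of colour~$t$ and level~$0$. If there are none, $E$ is~$P_{(t'',L)}$. So (i) follows from Proposition~\ref{P:Known}(iii).

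If $E$ has at most $K$ generators, indecomposability bounds their bidegrees, which leaves finitely many underlying graded modules. We have $\Hom_\KK(E,E[1])=0$, so the orbit of the differential under the automorphisms of the module is open in the variety of differentials (Voigt's lemma). A variety has finitely many disjoint open orbits, so there are finitely many possibilities for~$E$. By Proposition~\ref{P:Known}(iii), these objects determine~$g$.
\end{proof}

\section{The main inequality}\label{S:Ineq}

We now give weights to the layers. The aim of this section is Proposition~\ref{P:Main}: if the resulting vector admits an almost harmonic lower bound on a spherical coset, then it admits an explicit lower bound outside that coset. In this section, constants do not depend on the parameter~$q$, which is assumed to be larger than a suitable constant.

\subsection{Weights and sources}

For objects $E,F$, put
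$$\xx(E)=\sum_jq^j\dim E^j,\quad \yy(F)=\sum_iq^{-i}\dim F^i,\quad \langle E,F\rangle=\sum_kq^{1-k}h^k(E,F).$$
The pairing is $A$-invariant, and the term $\Hom^p(E^j,F^i)$ of~\eqref{E:SS} has weight $q^{1-p}q^{j-i}$ in it.

Let $\tau_\alpha(E)=\sum_jq^jr_j$, where $r_j$ is the dimension of the space of morphisms $E^j\to P_\alpha$ induced by morphisms $E\to P_\alpha[-j]$. Symmetrically, let $\sigma_\alpha(F)=\sum_iq^{-i}r'_i$, where $r'_i$ is the dimension of the space of morphisms $P_\alpha\to F^i$ induced by morphisms $P_\alpha[-i]\to F$.

\begin{lemm}
For all weighted objects $E,F$, and for $\alpha$ of colour $s\in S$, we have
\begin{gather}
\label{E:Pair}\langle E,F\rangle\ge\sum_{i,j}q^{j-i}h^1(E^j,F^i)+q\sum_\beta\tau_\beta(E)\sigma_\beta(F),\\
\label{E:Socle}\sum_iq^{-i}h^0(P_\alpha,F^i)\le\sigma_\alpha(F)+q\inv\yy_\alpha(F),\\
\label{E:Back}\xx_\alpha(sE)\le q\,\tau_\alpha(E)+2\xx_\alpha(E)+\sum_\beta e_{\alpha\beta}\xx_\beta(E).
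\end{gather}
\end{lemm}

\begin{proof}
By linearity, we may consider ordinary objects. The first sum in~\eqref{E:Pair} is the weight of the column $p=1$ of~\eqref{E:SS}. The composites $E\to P_\beta[-j]\to F[i-j]$ give surviving elements of the column $p=0$. They contribute the second sum because, the $P_\beta$ being distinct simple objects, composition
$$\textstyle\bigoplus_\beta\Hom^0(P_\beta,F^i)\otimes\Hom^0(E^j,P_\beta)\to\Hom^0(E^j,F^i)$$
is injective.

The morphisms counted by~$r'_i$ form the kernel of a map from $\Hom^0(P_\alpha,F^i)$ to $\Hom^2(P_\alpha,F^{i-1})$, a space of dimension at most $\dim_\alpha F^{i-1}$. This gives~\eqref{E:Socle}.

Finally, \eqref{E:Twist} and duality give $\xx_\alpha(sE)\le\xx_\alpha(E)+\langle E,P_\alpha\rangle$. The three columns contribute to $\langle E,P_\alpha\rangle$ at most $q\tau_\alpha(E)$, $\sum e_{\alpha\beta}\xx_\beta(E)$, and $q\inv\xx_\alpha(E)$.
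\end{proof}

\begin{defi}
Let $O=\sum_{s\in S}(P_s+4P_{s'})$. A \emph{source} is a nonzero weighted object $X=\sum_h\lambda_h\,hO$, with $h$ ranging over a finite subset of~$A$. Given~$X$, we put $x(g)=\xx(g\inv X)$ for $g$ in~$A$.
\end{defi}

The vector $x(g)$ is folded. It vanishes on~$S''$ and is positive on~$S'$. It is positive on~$S$ as well, since $A$ acts invertibly on the classes supported on~$S$. We have
\begin{equation}\label{E:Local}
x_i(gs)=x_i(g)\quad\text{for }i\ne s.
\end{equation}
If $E$ is supported on $S\cup S'$, then it is an iterated extension of shifts of summands of~$X$. Hence there is a number $K$, depending on $E$, $X$, and~$q$, such that
\begin{equation}\label{E:Compare}
\xx(g\inv E)\le K\,x(g)\quad\text{for every }g.
\end{equation}
When two objects have no colour in common, only the middle column of their Hom complex is nonzero. This gives
\begin{equation}\label{E:Test}
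x_t(g)=\langle X,gP_{t''}\rangle,\qquad \yy_s(gP_{t''})=\langle P_{s'},gP_{t''}\rangle=\xx_t(g\inv P_{s''}),
\end{equation}
where the last equality also uses the symmetry between $s'$ and~$s''$.

\subsection{Choosing a point in a spherical coset}

Multiplying by~$\Delta_I$ eventually brings $x$ down to the size of its boundary values. We look for a point where this has just happened, so that every step backwards is expensive.

\begin{lemm}\label{L:Anchor}
For every $\Lambda\ge1$, there exists~$K$ such that the following holds for $q\ge K$. Let $X$ be a source, $I$ be spherical, $a\in A$, and $N\ge|x(a)|_{\partial I}$, with $N>0$. Then, for some $b$ in~$aA_I$, the number $N'=N+|x(b)|_I$ satisfies $N'\le KN$, and $q\,\tau_\alpha(b\inv X)\ge\Lambda N'$ holds for every~$\alpha$ with colour in~$I$.
\end{lemm}

\begin{proof}
Put $\Delta=\Delta_I$, $r=\ell(\Delta)$, and $\phi(g)=N+|x(g)|_I$ for $g$ in~$aA_I$. Apply $\Delta\inv$ to the composition factors of the layers of~$g\inv X$. By Lemma~\ref{L:Sph}, those with colour in~$I$ lose one level, and the others keep their level. Those with colour outside $I\cup\partial I$ are unchanged. So, for some constant~$C_1$,
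\begin{equation}\label{E:Push}
\phi(g\Delta)\le C_1(N+\phi(g)/q).
\end{equation}
By iteration, the set $B=\{g\in aA_I\mid\phi(g)\le2C_1N\}$ is nonempty for $q>2C_1$.

We claim that $\ell$ is bounded below on~$B$. Let $P$ be as in Proposition~\ref{P:Known}(ii). By~\eqref{E:Compare} applied to~$aP$, there is a~$k$ such that $g\inv aP$ lies in~$\KK^{\le k}$ for every $g$ in~$B$. Choose $m$ such that $g\inv a\Delta^m$ is positive. This element sends~$P$ into~$\KK^{\le k+m}$, so its length is at most $(k+m)r$. Hence we have $\ell(g)\ge\ell(a)-kr$.

Let $R\ge1$ be specified below. Start from an element of~$B$ with minimal exponent sum, and repeatedly replace the current element~$g$ by some $gs\inv$ with $s\in I$ and $\phi(gs\inv)\le R\,\phi(g)$, as long as this is possible. Assume $q\ge2C_1R^{r+1}$. If $r+1$ steps led to an element~$g$, then $g\Delta$ would lie in~$B$ by~\eqref{E:Push}, contradicting minimality. So the process stops at some~$b$ with $\phi(b)\le2C_1R^rN$.

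By~\eqref{E:Local}, we then have $x_s(bs\inv)>(R-1)\phi(b)$ for every~$s$ in~$I$. As the vectors~$x(g)$ are folded, \eqref{E:Back} gives $q\tau_\alpha(b\inv X)\ge c(R-C)\phi(b)$ for \emph{every}~$\alpha$ of colour~$s$. It suffices to choose $R$ with $c(R-C)\ge\Lambda$.
\end{proof}

\subsection{Leaving the coset}

\begin{prop}\label{P:Main}
Let $X$ be a source, $a\in A$, and $I\subseteq T\subseteq S$, with $I$ spherical and $T$ nonempty. Let $v\in\mathbb R^{\Sh}$ agree with~$x(a)$ on $(T\cup\partial T)\setminus I$, and put $N=|v|_{T\cup\partial T}$. Assume that, for some $\eps$ in $[1/q,1]$,
$$|\mu_s(v)|\le\eps N\quad\text{and}\quad x_s(h)\ge v_s-\eps N\qquad\text{for all }s\in I,\ h\in aA_I.$$
Then there exists $b$ in~$aA_I$ with $|x(b)|_T\le CN$ and the following property. For $g\in A_T$ and $t\in T$, put $y=\yy(gP_{t''})$ and $V=1+|y|_{T\setminus I}$. Then, for some $\sigma\ge0$, we have
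\begin{gather}
\label{E:Main1}x_t(bg)\ge v_t+\sum_{s\in T\setminus I}\mu_s(v)y_s+N\sigma-C\eps NV,\\
\label{E:Main2}|y|_I\le C(V+\sigma).
\end{gather}
\end{prop}

\begin{proof}
Take $b$ and~$N'$ from Lemma~\ref{L:Anchor}. The value of~$\Lambda$ will be chosen at the end, and the constants that appear before then do not depend on it. Replacing $X$ by~$b\inv X$, we assume $b=1$. Put $Y=gP_{t''}$, which is supported on $T\cup\{t''\}$, and let $\sigma$ be the sum of the~$\sigma_\alpha(Y)$ with colour in~$I$. By~\eqref{E:Test} and~\eqref{E:Pair}, we have
\begin{equation}\label{E:Start}
x_t(g)\ge\sum_{i,j}q^{j-i}h^1(X^j,Y^i)+\Lambda N'\sigma.
\end{equation}
We estimate the sum in three steps.

\smallskip\emph{Step 1: removing the subobjects supported on~$I$.}
Let $K^i$ be the largest subobject of~$Y^i$ supported on~$I$, and put $\overline Y{}^i=Y^i/K^i$. Let $\overline y=\sum q^{-i}\dim\overline Y{}^i$ and $\eta=|y-\overline y|_I$. Lemma~\ref{L:Sph}(iii) and~\eqref{E:Socle} give $\eta\le C(\sigma+|y|_I/q)$.

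By Lemma~\ref{L:Sph}(ii), each $\Delta_I\inv\overline Y{}^i$ lies in~$\HH$, so the image of~$\overline y$ under the longest element of~$W_I$ is nonnegative. That element negates and permutes the basis vectors with colour in~$I$, whence $|\overline y|_I\le CV$. For $q$ large, these two estimates imply~\eqref{E:Main2} and
\begin{equation}\label{E:Eta}
\eta\le C(\sigma+V/q).
\end{equation}
Moreover, we have $h^1(X^j,Y^i)\ge h^1(X^j,\overline Y{}^i)-h^2(X^j,K^i)$. By~\eqref{E:Euler}, replacing $Y^i$ by~$\overline Y{}^i$ in~\eqref{E:Start} thus costs at most $CN'\eta$.

\smallskip\emph{Step 2: making $y$ subharmonic.}
Choose $w$ in~$W_I$ such that $z=w\inv y$ has minimal sum of coordinates. Then $z$ is folded, subharmonic on~$I$, and equal to~$y$ outside~$I$. By~\eqref{E:Main2}, we have $|z|_{\Sh}\le C(V+\sigma)$.

By Lemma~\ref{L:Sph}(ii), $w\inv\overline Y{}^i$ lies in~$\HH$, and there is a triangle $M'_j[1]\to w\inv X^j\to M_j$ with $M_j,M'_j$ in~$\HH$. There is no nonzero morphism from $M'_j[1]$ to an object of~$\HH$, so
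$$h^1(X^j,\overline Y{}^i)=h^1(w\inv X^j,w\inv\overline Y{}^i)\ge h^1(M_j,w\inv\overline Y{}^i)\ge[\dim M_j,w\inv\dim\overline Y{}^i].$$
Put $m=\sum q^j\dim M_j$ and $m'=\sum q^j\dim M'_j$. Outside~$I$, the vector~$m$ agrees with~$x(1)$. Applying $w\inv$ to composition factors gives $|m|_I+|m'|_I\le CN'$. As $z-w\inv\overline y$ is supported on~$I$ and has size at most~$C\eta$, we obtain
$$\sum_{i,j}q^{j-i}h^1(X^j,\overline Y{}^i)\ge[m,w\inv\overline y]\ge[m,z]-CN'\eta.$$

\emph{Step 3: using the hypothesis at the point~$w$.}
Subadditivity gives $x(w)\le m+m'/q$. Hence $(m-v)_\alpha\ge-C\eps N'$ holds for $\alpha$ with colour in~$I$, whereas $m-v$ vanishes on the rest of $T\cup\partial T$. Since $z$ is subharmonic on~$I$, we deduce
$$[m,z]=[v,z]+\sum_\alpha(m-v)_\alpha\,\mu_\alpha(z)\ge[v,z]-C\eps N'(V+\sigma).$$
Finally, we have $z_{t''}=1$ and $\mu_{t''}(v)=v_t$, whence
$$[v,z]\ge v_t+\sum_{s\in T\setminus I}\mu_s(v)y_s-C\eps N(V+\sigma).$$

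By~\eqref{E:Eta} and $1/q\le\eps\le1$, the errors add up to at most $C_2N'(\sigma+\eps V)$, where $C_2$ does not depend on~$\Lambda$. Take $\Lambda=C_2+1$. Then \eqref{E:Start} and $N\le N'\le KN$ give~\eqref{E:Main1}.
\end{proof}

\section{Centres}\label{S:Centres}

Each source defines a height on~$A$ (Subsection~\ref{SS:Height}). We show that its approximate local minima fall into well separated classes (Subsection~\ref{SS:Minima}), and that a class can be followed when the source varies (Subsection~\ref{SS:Transport}). The outcome is Proposition~\ref{P:Centres}.

\subsection{The height}\label{SS:Height}

\begin{defi}
Given a source and an element~$g$ of~$A$, let $u(g)$ be the largest vector of~$\mathbb R^{\Sh}$ that is at most~$x(g)$ and is subharmonic on~$S$. For $s\in S$ and $\rho>0$, put
$$H(g)=\sum_{s\in S}\log u_s(g),\quad\nu_s(g)=\frac{\mu_s(u(g))}{u_s(g)},\quad I_\rho(g)=\{s\in S\mid\nu_s(g)\le\rho\}.$$
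\end{defi}

The vector~$u(g)$ exists because a supremum of subharmonic vectors is subharmonic. It agrees with~$x(g)$ on the frames, and it satisfies $u_s\ge\min(x_s,x_{s'}/2)>0$. By maximality,
\begin{equation}\label{E:Contact}
\nu_s(g)>0\quad\text{implies}\quad u_s(g)=x_s(g).
\end{equation}

Fix $\Theta$ in~$(0,1]$ such that no matrix~$e_I$ has its spectral radius in $(2,2+\Theta]$. For $s$ in~$I_\Theta(g)$, we have $\sum_ie_{si}u_i\le(2+\Theta)u_s$. Therefore \emph{$I_\Theta(g)$ is semidefinite}. Moreover, if $J$ is a connected subset of~$I_\Theta(g)$, we have
\begin{equation}\label{E:Harnack}
|u(g)|_{J\cup\partial J}\le C\,u_t(g)\quad\text{for every }t\in J.
\end{equation}

Let $d(v,v')=\max_{i\in S\cup S'}|\log(v_i/v'_i)|$. As $2+\nu_s$ is the ratio $\sum_ie_{si}u_i/u_s$, the numbers $\nu_s,\nu'_s$ associated with two vectors $u,u'$ satisfy
\begin{equation}\label{E:Nu}
|\nu'_s-\nu_s|\le20\,d(u,u')\quad\text{whenever }\nu_s\le1\text{ and }d(u,u')\le1.
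\end{equation}

We choose a small $\kappa>0$, subject to finitely many conditions of the form $C\kappa<1$ that appear below, and put
$$\theta=\kappa\Theta,\qquad\zeta=\kappa^{|S|+1}\theta,\qquad\delta=\zeta/(20|S|).$$
Then we fix $q\ge1/\zeta$, large enough for Section~\ref{S:Ineq}. In Subsection~\ref{SS:Minima}, constants depend neither on~$\kappa$ nor on~$q$.

\subsection{Local minima}\label{SS:Minima}

\begin{defi}
We say that $a$ is a \emph{weak minimum} of a source if $H(a)\le H(g)+\zeta$ holds for every $g$ in~$aA_{I_\theta(a)}$. We say that it is a \emph{strong minimum} if $H(a)\le H(g)+\zeta/2$ holds for every $g$ in~$aA_{I_{2\theta}(a)}$.
\end{defi}

Let $a$ be a weak minimum. Two consecutive sets among the $I_{\kappa^k\theta}(a)$ with $0\le k\le|S|+1$ coincide. So we can choose $\eps$ in $[\zeta,\kappa\theta]$ such that $I_\eps(a)=I_{\eps/\kappa}(a)$. In the next two lemmas, we write
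$$I=I_\eps(a),\qquad T=I_\Theta(a),\qquad u=u(a).$$
A component of~$T$ is called \emph{flat} if it is affine and included in~$I$. The other components meet~$I$ in a spherical set.

\begin{lemm}\label{L:Inside}
For $g$ in~$aA_I$ and $s$ in~$I$, we have $x_s(g)\ge(1-C\eps)u_s$.
\end{lemm}

\begin{proof}
Let $J$ be the component of~$s$ in~$I$. By~\eqref{E:Local}, we may assume $g\in aA_J$. Suppose $x_s(g)=(1-\lambda)u_s$ with $\lambda>0$, and put $u'=u(g)$.

Outside~$I$, \eqref{E:Contact} gives $u'\le x(g)=x(a)=u$. Next, consider the vector equal to $\max(u,u')$ on $I\setminus J$ and to~$u$ elsewhere. It is subharmonic on~$S$ and at most~$x(a)$, so $u'\le u$ holds on $I\setminus J$ as well. Finally, the set $J^\circ=J\setminus\{s\}$ is spherical, and $u'\le u$ holds on its boundary. On~$J^\circ$, this gives $(2-e_{J^\circ})(u'-u)\le\eps u$, whence $u'\le(1+C\eps)u$ by~\eqref{E:Harnack}.

Summing logarithms, we find $-\zeta\le H(g)-H(a)\le\log(1-\lambda)+C\eps$, whence $\lambda\le C\eps$.
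\end{proof}

\begin{lemm}\label{L:Key}
{\rm(i)} There exists $b$ in~$aA_I$ such that, for every nonflat component~$J$ of~$T$, every $t\in J$, and every $g\in A_J$, we have
$$x_t(b)\le Cu_t\quad\text{and}\quad|\yy(gP_{t''})|_S\le C\zeta\inv\bigl(1+x_t(bg)/u_t\bigr).$$

{\rm(ii)} The height is bounded below on~$aA_T$. If $a'\in aA_T$ satisfies $H(a')\le H(a)$, then we have $a'\in aA_I$ and $d(u(a'),u)\le C\eps$.
\end{lemm}

\begin{proof}
(i) For each nonflat component~$J$, apply Proposition~\ref{P:Main} to the pair $I\cap J\subseteq J$ and the vector $v=u$. By Lemma~\ref{L:Inside} and~\eqref{E:Contact}, the hypotheses hold with $C\eps$ in place of~$\eps$. We obtain a point~$ab_J$, and we put $b=a\prod_Jb_J$. By~\eqref{E:Local}, the factors coming from other components do not affect the coordinates in~$J$.

By~\eqref{E:Harnack}, the number $N=|u|_{J\cup\partial J}$ is comparable to each~$u_t$ with $t\in J$. For $s$ in $J\setminus I$, we thus have $\mu_s(u)\ge c(\eps/\kappa)N$. For $\kappa$ small, this absorbs the error $C\eps N|y|_{J\setminus I}$ in~\eqref{E:Main1}, which becomes
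\begin{equation}\label{E:Growth}
x_t(bg)/u_t\ge1-C\eps+c(\eps/\kappa)|y|_{J\setminus I}+\sigma.
\end{equation}
Together with~\eqref{E:Main2}, this proves~(i).

(ii) Let $a'\in aA_T$. We have $x(a')\ge(1-C\eps)u$: this follows from~\eqref{E:Growth} on nonflat components, from Lemma~\ref{L:Inside} on flat ones, and from~\eqref{E:Local} outside~$T$. By maximality, we deduce $u(a')\ge(1-C\eps)u$. So $H$ is bounded below, and $H(a')\le H(a)$ implies $d(u(a'),u)\le C\eps$.

Assume $H(a')\le H(a)$, and write $a'=bg$. Let $t\in T\setminus I$, let $J$ be its component in~$T$, and let $g_J$ be the projection of~$g$ to~$A_J$. We have $\nu_t(a)>\eps/\kappa$, so \eqref{E:Nu} excludes $\nu_t(a')=0$. By~\eqref{E:Contact}, we get $x_t(a')=u_t(a')\le(1+C\eps)u_t$. Then \eqref{E:Growth} gives $\yy_t(g_JP_{t''})\le C\kappa$. A generator of colour~$t$ and level~$0$ would contribute at least~$c$ to this number. So, for $\kappa$ small, there is none, and Lemma~\ref{L:Frame}(i) gives $g\in A_{T\setminus\{t\}}$. As this holds for each~$t$ in $T\setminus I$, we conclude that $g$ lies in~$A_I$.
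\end{proof}

For weak minima $a,a'$ of the same source, write $a\sim a'$ if $a\inv a'$ lies in $A_{I_\Theta(a)\cap I_\Theta(a')}$. The point is that this condition improves itself.

\begin{lemm}\label{L:Classes}
The relation $a\sim a'$ implies
\begin{equation}\label{E:Improve}
a\inv a'\in A_{I_\theta(a)\cap I_\theta(a')}\quad\text{and}\quad d(u(a),u(a'))\le\theta.
\end{equation}
It is an equivalence relation, and each class contains a strong minimum.
\end{lemm}

\begin{proof}
By symmetry, assume $H(a')\le H(a)$. Then \eqref{E:Improve} follows from Lemma~\ref{L:Key}(ii), from~\eqref{E:Nu}, and from $\eps\le\kappa\theta$. If $a\sim a'\sim a''$ holds, then $a\inv a''$ lies in~$A_{I_\theta(a')}$, and $I_\theta(a')$ is included in $I_{21\theta}(a)\cap I_{21\theta}(a'')$. So $\sim$ is transitive.

Given a weak minimum~$a$, choose $a'$ in~$aA_T$ with $H(a')\le H(a)$ and with $H(a')$ within $\zeta/2$ of the infimum of~$H$ on~$aA_T$. Lemma~\ref{L:Key}(ii) and~\eqref{E:Nu} give $a'\in aA_I$ and $I\subseteq I_{2\theta}(a')\subseteq T$. So $a'$ is a strong minimum, and it is equivalent to~$a$.
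\end{proof}

\subsection{Varying the source}\label{SS:Transport}

From now on, $\kappa$ and~$q$ are fixed, and constants may depend on them. For sources $X,X'$, put
$$d(X,X')=\sup_{g\in A}d(x(g),x'(g)).$$
This is finite by~\eqref{E:Compare}, and it is an $A$-invariant pseudodistance that satisfies
\begin{equation}\label{E:Convex}
d(X,e^\rho X)=|\rho|,\qquad d(X+Y,X'+Y')\le\max(d(X,X'),d(Y,Y')).
\end{equation}
Two sources are \emph{close} if their distance is less than~$\delta$. A \emph{chain} is a finite sequence of sources in which consecutive entries are close. A \emph{filling} of a closed chain is a triangulated disc with a source at each vertex, such that adjacent sources are close and the boundary is the given chain.

\begin{lemm}\label{L:Cone}
Any two sources $X,Y$ are joined by a chain of length at most $C(1+d(X,Y))$. Every closed chain has a filling. If its length is~$m$ and its steps are at most~$\delta/2$, then $Cm^2$ triangles suffice.
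\end{lemm}

\begin{proof}
Let $D\ge d(X,Y)+\log(4/\delta)$ be a multiple of~$\delta/2$. By~\eqref{E:Convex}, the sources $X+e^{j\delta/2}Y$ with $|j|\le2D/\delta$ form a chain. It starts within $\delta/4$ of~$X$ and ends within $\delta/4$ of~$e^DY$. Rescaling then leads to~$Y$.

For a closed chain $X_1,\dots,X_m$, do this for each~$X_i$, with $Y=X_1$ and a common~$D$. We obtain a cylindrical grid, in which we cut each square along a diagonal. Add the given chain as a first row, and cone off the last row to~$e^DY$. By~\eqref{E:Convex}, this is a filling when $D$ is large enough. If the steps are at most~$\delta/2$, we can take $D\le Cm$.
\end{proof}

\begin{lemm}\label{L:Principal}
One can select a class of weak minima for each source, called its \emph{principal class}, with the following properties.

{\rm(i)} If $X,X'$ are close, every strong minimum in the principal class of~$X$ lies in the principal class of~$X'$.

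{\rm(ii)} The selection is $A$-equivariant and invariant under rescaling, and the principal class of~$O$ is~$\{1\}$.

{\rm(iii)} For $s\in S$ and $0\le\lambda\le1$, every element~$a$ of the principal class of $(1-\lambda)O+\lambda\,sO$ is a power of~$s$ and satisfies $I_\Theta(a)\subseteq\{s\}$.
\end{lemm}

\begin{proof}
The vector $u(g)$ is a monotone and homogeneous function of~$x(g)$. So, when passing from~$X$ to a close source~$X'$, it moves by less than~$\delta$, and $H(g)$ changes by less than~$\zeta/20$. By~\eqref{E:Nu}, a strong minimum of~$X$ is a weak minimum of~$X'$. By~\eqref{E:Improve} and~\eqref{E:Nu}, two common weak minima of $X$ and~$X'$ that are equivalent for one source are equivalent for the other. Hence, using strong representatives, we obtain a map $f_{X,X'}$ from the classes of~$X$ to those of~$X'$.

The map $f_{X,X}$ is the identity. If $X,X',X''$ are pairwise close, we have $f_{X',X''}\circ f_{X,X'}=f_{X,X''}$. Indeed, let $a$ and~$a'$ be strong minima of $X$ and~$X'$ that are equivalent for~$X'$. Both are weak minima of~$X''$, so they are equivalent for~$X''$. By Lemma~\ref{L:Cone}, transporting a class along a chain therefore depends only on the ends of the chain.

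For the source~$O$, we have $u(1)=x(1)$, $H(1)=0$, and $\nu_s(1)\ge2$ for every~$s$. So $\{1\}$ is a class. We define principal classes by transporting this one. Then (i) and invariance under rescaling are clear.

Consider the source $(1-\lambda)O+\lambda\,sO$, which depends continuously on~$\lambda$. At every power of~$s$, and for $t\ne s$, we have $x_t=1$ and $x_{t'}=4$, whence $\nu_t\ge2$ and $u_t=1$. So a class that meets~$A_{\{s\}}$ is included in it, and (iii) follows by transport from $\lambda=0$.

It remains to see that the principal class of~$sO$ is~$\{s\}$, which implies equivariance. By~(iii), it suffices to check that $s^k$ is not a weak minimum of~$O$ for $k\ne0$. Let $i\ne s$. By~\eqref{E:Twist}, the cone of $s^jP_i\to s^{j+1}P_i$ is $e_{si}P_s[-j]$ for every integer~$j$. So, for $k\ne0$, the layer~$0$ of~$s^{-k}P_i$ has $s$-coordinate~$e_{si}$. This gives $x_s(s^k)\ge\sum_ie_{si}x_i\ge4$, whence $\nu_s(s^k)=0$ and $H(s^k)\ge\log2>H(1)+\zeta$.
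\end{proof}

\subsection{Centres of close sources}

\begin{defi}
A \emph{centre} of a source is a pair $(b,\JJ)$ obtained as follows. Take a strong minimum~$a$ in the principal class, and a number~$\eps$ as in Subsection~\ref{SS:Minima}. Then $b$ is an element provided by Lemma~\ref{L:Key}(i), and $\JJ$ is the set of flat components.
\end{defi}

Every source has a centre. The notion is $A$-equivariant and invariant under rescaling, and the only centre of~$gO$ is $(g,\varnothing)$.

\begin{prop}\label{P:Centres}
There is a constant~$R$ with the following property. Let $(b_k,\JJ_k)$, for $k=1,2,3$, be centres of pairwise close sources~$X_k$. Then there is a semidefinite set~$U$ such that, for all $k,l$,

{\rm(i)} every member of~$\JJ_k$ is a component of~$U$, and $b_k\inv b_l$ lies in~$A_U$;

{\rm(ii)} if $J$ is a component of~$U$ not in $\JJ_k\cup\JJ_l$, the projection of $b_k\inv b_l$ to~$A_J$ has length at most~$R$.
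\end{prop}

\begin{proof}
Let $a_k$ be the strong minimum used for the $k$th centre. We compute $u^k=u(a_k)$ and the sets $I_\rho(a_k)$ with respect to~$X_k$, and we write $x^k$ for the function associated with~$X_k$. By Lemma~\ref{L:Principal}(i), $a_k$ and~$a_l$ are equivalent weak minima of~$X_l$. So \eqref{E:Improve} gives $a_k\inv a_l\in A_{I_\theta(a_l)}$ and $d(u^k,u^l)\le2\theta$.

Put $U=\bigcup_kI_\theta(a_k)$. By~\eqref{E:Nu}, $U$ is included in $I_{41\theta}(a_k)$, hence in~$I_\Theta(a_k)$, for each~$k$. So $U$ is semidefinite, and (i) holds.

Let $J$ be as in~(ii), and let $g$ be the projection of $b_k\inv b_l$ to~$A_J$. The component of~$I_\Theta(a_k)$ that includes~$J$ is not flat, for otherwise it would be included in~$U$, hence equal to~$J$. The same holds for~$l$. For $t$ in~$J$, the first inequality of Lemma~\ref{L:Key}(i), applied to~$X_l$, gives
$$x^k_t(b_kg)=x^k_t(b_l)\le e^\delta x^l_t(b_l)\le Cu^l_t\le Cu^k_t.$$
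The second one, applied to~$X_k$, then bounds $\yy(gP_{t''})$. Exchanging $k$ and~$l$ bounds $\yy(g\inv P_{s''})$ for $s$ in~$J$, hence $\xx(gP_{t''})$ by~\eqref{E:Test}. As $q^j+q^{-j}\ge1$ holds for every~$j$, the number of generators of each $gP_{(t'',L)}$ is bounded. By Lemma~\ref{L:Frame}(ii), $g$ lies in a fixed finite set.
\end{proof}

\section{The affine case}\label{S:Affine}

Proposition~\ref{P:Centres} says nothing inside a flat component, so affine types require a separate argument. We use subword reversing in the Garside group of McCammond and Sulway. That group has infinitely many simple elements, and the task is to control the size of those that appear.

\begin{prop}\label{P:Affine}
If $U$ is semidefinite, the Dehn function of~$A_U$ is $O(n^4)$.
\end{prop}

Spherical types have an at most quadratic Dehn function~\cite{Tat,Cha}, and sorting the letters in a direct product has a quadratic cost. So, in this section, we assume that $S$ itself is affine.

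\subsection{The Garside completion}

Fix a Coxeter element~$w$ of~$W$. In~\cite{McS}, a set $\LL=\LL_W\cup\LL_F$ of Euclidean isometries is constructed, equipped with a length function. Call \emph{relation} an equality $ab=c$ between elements of~$\LL$ in which lengths add, and let $G$ be the group presented by~$\LL$ and these relations. The following facts are established in \cite[Sections~5--10]{McS}; see also \cite[Sections~2, 3, 6, and~7]{PaS}.

\begin{itemize}
\item[(a)] The set $\LL$ is the lattice of simple elements of a Garside structure on~$G$, with Garside element~$w$.
\item[(b)] The set $\LL_W$ is the interval $[1,w]$ of~$W$ for the reflection length. It includes~$S$, and this identifies~$A$ with the subgroup of~$G$ generated by~$\LL_W$.
\item[(c)] The set $\LL_F$ is finite and invariant under conjugation by~$w$. Every relation is a relation of~$\LL_W$ or a relation of~$\LL_F$.
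\item[(d)] The subgroup~$D$ generated by $\LL_W\cap\LL_F$ has the form $D_0\rtimes\langle w\rangle$, where $D_0$ is a direct product of Artin--Tits groups of type~$\widetilde{\mathrm A}$.
\item[(e)] All but finitely many elements of~$\LL_W$ are vertical elliptic isometries, \emph{vertical} for short. These form finitely many orbits under conjugation by~$w$, all infinite. If $a$ is vertical, so are $a\inv w$ and~$wa\inv$, and $a$ has finitely many divisors in~$\LL_W$.
\end{itemize}

Choose $p>0$ such that conjugation by~$w^p$, denoted by~$\varphi$, fixes each of the finitely many nonvertical elements of~$\LL$. Then $D_0\times\langle w^p\rangle$ has finite index in~$D$. Groups of type~$\widetilde{\mathrm A}$ are biautomatic~\cite{CPe}, so the Dehn function of~$D$ is at most quadratic.

Choose a representative~$a_0$ in each $\varphi$-orbit of vertical elements, and define the \emph{size} of~$\varphi^k(a_0)$ to be~$|k|$. Nonvertical elements have size~$0$. Fix words in~$S^{\pm1}$ as follows: a word~$z$ for~$w^p$, and a word~$\widehat a$ for each element~$a$ of~$\LL_W$ that is a representative or is nonvertical. For $a=\varphi^k(a_0)$, put $\widehat a=z^k\widehat a_0z^{-k}$.

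\begin{lemm}\label{L:Size}
In a relation, the size of each entry exceeds the larger of the two other sizes by at most~$C$. If $ab=c$ has its entries in~$\LL_W$, with sizes at most~$m$, then the word $\widehat a\,\widehat b\,\widehat c\,{}\inv$ has area at most $C(m+1)$ in~$A$.
\end{lemm}

\begin{proof}
A vertical element~$v$ occurs in finitely many relations. Indeed, by~(c), these are relations of~$\LL_W$, and each is determined by the position of~$v$ and by a divisor of $v$, $v\inv w$, or~$wv\inv$. So relations form finitely many $\varphi$-orbits, and the vertical entries of a relation have sizes within~$C$ of each other. If two entries are fixed by~$\varphi$, so is the third. This proves the first assertion.

A relation with sizes at most~$m$ is the image under~$\varphi^k$, with $|k|\le m+C$, of a member of a fixed finite list. For $a$ vertical, $z^k\widehat az^{-k}$ is freely equal to the word attached to~$\varphi^k(a)$. For $a$ nonvertical, it is transformed into~$\widehat a$ by $|k|$ applications of the equality $z\widehat a=\widehat az$, which has bounded area.
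\end{proof}

\subsection{Reversing}

\begin{proof}[Proof of Proposition~\ref{P:Affine}]
Consider a word of length~$n$ in~$S^{\pm1}$ that represents~$1$, and view it as a word in~$\LL^{\pm1}$. A reversing step \cite[Section~II.4]{Dir} replaces a factor $a\inv b$ by $b'a'{}\inv$, where $ab'=ba'$ is the right lcm of $a$ and~$b$. It uses two relations and, if trivial letters are kept, it preserves the length. Performing all available steps in parallel, we reach in at most $n$ rounds a word $uv\inv$ with $u,v$ positive. A Garside monoid embeds in its group, so $u$ and~$v$ represent the same element of the monoid. Hence reversing $u\inv v$ leads, in at most $n$ further rounds, to a word whose letters are all trivial.

We obtain a van Kampen diagram over the presentation of~$G$ with $O(n^2)$ triangles. By Lemma~\ref{L:Size}, each round increases sizes by a bounded amount, so all labels have size~$O(n)$.

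Let $Q$ be the union of the closed triangles that have a label outside~$\LL_W$. By~(c), all labels in~$Q$ lie in~$\LL_F$. An edge labelled outside~$\LL_W$ is not on the boundary of the diagram, so it has triangles of~$Q$ on both sides. Therefore, the frontier of~$Q$ is labelled in $\LL_W\cap\LL_F$. Filling in the holes of~$Q$ gives disjoint subdiagrams, of total perimeter~$O(n^2)$, whose boundary words represent~$1$ in~$D$. As $D$ is a subgroup of~$A$ with at most quadratic Dehn function, the corresponding words in~$S^{\pm1}$ have total area $O(n^4)$ in~$A$. By Lemma~\ref{L:Size}, the remaining triangles have total area~$O(n^3)$.
\end{proof}

\section{Filling loops and conjugating elements}\label{S:Fill}

We now put things together.

\subsection{The isoperimetric inequality}

\begin{proof}[Proof of Theorem~A]
Consider a word of length~$n$ that represents~$1$, and let $g_0,\dots,g_n$ be the elements represented by its prefixes. Join $g_kO$ to~$g_{k+1}O$ by a line segment, subdivided into a bounded number of steps at most~$\delta/2$. By Lemma~\ref{L:Cone}, the resulting closed chain has a filling with $O(n^2)$ triangles. Choose a centre $(b_p,\JJ_p)$ at each vertex~$p$, and label each edge $(p,p')$ by~$b_p\inv b_{p'}$.

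By Lemma~\ref{L:Principal}(iii), $\JJ_p$ is empty on the boundary, and the labels along the segment associated with a letter~$s^{\pm1}$ are powers of~$s$. So the boundary word is freely equal to the given word. By Proposition~\ref{P:Centres}, the labels of each triangle lie in some~$A_U$ with $U$ semidefinite. Their projections to the components of~$U$ have length at most~$R$, except on flat components. We shall shorten the latter projections.

Let $J$ be affine. Call a vertex~$p$ \emph{$J$-flat} if $J$ belongs to~$\JJ_p$, and let $Q_J$ be the union of the closed triangles with a $J$-flat vertex. For these triangles, $J$ is a component of~$U$. So their labels lie in $A_J\times A_{J^\perp}$, where $J^\perp=S\setminus(J\cup\partial J)$. On each component of~$Q_J$, the elements~$b_p$ therefore lie in a single coset of $A_J\times A_{J^\perp}$. Hence there is a function~$\pi$ from the vertices of~$Q_J$ to~$A_J$ such that the label of each edge $(p,p')$ of~$Q_J$ projects to $\pi(p)\inv\pi(p')$.

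Consider the graph formed by all vertices of~$Q_J$ and by those edges of~$Q_J$ that have no $J$-flat end. Choose a base vertex~$p_0$ in each of its components, and put $\pi'(p)=\pi(p_0)\inv\pi(p)$ for $p$ in that component. Along an edge of this graph, $\pi$ changes by an element of length at most~$R$. So we have $|\pi'(p)|\le Cn^2$ for every~$p$. On each edge $(p,p')$ of~$Q_J$, replace the $A_J$-projection of the label by $\pi'(p)\inv\pi'(p')$.

Only edges with a $J$-flat end are modified, and all triangles that contain such an edge are in~$Q_J$. So the boundary word is unchanged, and the product of the labels around each triangle is still~$1$. In a given triangle, distinct sets~$J$ affect distinct direct factors of~$A_U$, so all the modifications can be made simultaneously.

Every label now has length~$O(n^2)$. Represent it by a geodesic word. By~\cite{ChP}, this is a word in~$U^{\pm1}$ for each adjacent triangle. By Proposition~\ref{P:Affine}, each triangle has area~$O(n^8)$, and there are $O(n^2)$ of them.
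\end{proof}

\subsection{The case without affine subsets}

\begin{proof}[Proof of Theorem~B]
There are no flat components, so a centre is just an element of~$A$. By Proposition~\ref{P:Centres}, centres of close sources are at bounded distance. In the previous proof, all labels then have bounded length, and the area is~$O(n^2)$.

By Lemma~\ref{L:Cone}, centres $b,b'$ of arbitrary sources $X,X'$ satisfy
\begin{equation}\label{E:Lip}
|b\inv b'|\le C(1+d(X,X')).
\end{equation}
We now argue as for semihyperbolic groups~\cite{AlB}. Assume $h=k\inv gk$, and put $m=1+|g|+|h|$. For $j$ in~$\mathbb Z$, let $b_j$ be a centre of $X_j=O+e^{j\delta/2}kO$. Consecutive~$b_j$ are at bounded distance. Moreover, $b_j$ is at bounded distance from~$1$ for $j\ll0$, and from~$k$ for $j\gg0$. By~\eqref{E:Convex}, we have
$$d(X_j,gX_j)\le\max(d(O,gO),d(O,hO))\le Cm.$$
As $gb_j$ is a centre of~$gX_j$, \eqref{E:Lip} gives $|b_j\inv gb_j|\le Cm$.

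Thus $g$ and~$h$ are conjugate if and only if they are connected by a sequence of conjugations by letters of~$S^{\pm1}$ that stays in the ball of radius~$Cm$. This ball is finite and the word problem is solvable, so the condition is decidable.
\end{proof}

\subsection{Further questions}

Flat components cannot be dispensed with in Proposition~\ref{P:Centres}. In type~$\widetilde{\mathrm A}_2$ with generators $\mathtt a,\mathtt b,\mathtt c$, the element $g=(\mathtt{abc})^n$ has length~$3n$. It is the lift of a reduced word, so the complexes $g^{\pm1}P_\alpha$ have bounded levels and a number of generators polynomial in~$n$. Hence $d(O,gO)$ is $O(\log n)$, and \eqref{E:Lip} fails. This is a limitation of the method, and we have no reason to believe that the exponent~$10$ is optimal.

\begin{ques}
Can flat components be traversed at a controlled speed, so as to obtain a quadratic isoperimetric inequality in every type?
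\end{ques}

\begin{ques}
When $S$ has no affine subset, can the paths of centres be replaced by a regular language, making $A$ biautomatic?
\end{ques}

\begin{thebibliography}{99}

\bibitem{AlB} J.M.\,Alonso and M.R.\,Bridson, \emph{Semihyperbolic groups}, Proc. London Math. Soc. 70 (1995).

\bibitem{BCH} R.\,Blasco-Garc\'ia, M.\,Cumplido, D.F.\,Holt, R.\,Morris-Wright, and S.\,Rees, \emph{Rewriting in Artin groups without $A_3$ or $B_3$ subdiagrams}, preprint (2024).

\bibitem{BrT} C.\,Brav and H.\,Thomas, \emph{Braid groups and Kleinian singularities}, Math. Ann. 351 (2011).

\bibitem{BrM} T.\,Bridgeland and A.\,Maciocia, \emph{Complex surfaces with equivalent derived categories}, Math. Z. 236 (2001).

\bibitem{Cha} R.\,Charney, \emph{Artin groups of finite type are biautomatic}, Math. Ann. 292 (1992).

\bibitem{ChP} R.\,Charney and L.\,Paris, \emph{Convexity of parabolic subgroups in Artin groups}, Bull. London Math. Soc. 46 (2014).

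\bibitem{CPe} R.\,Charney and D.\,Peifer, \emph{The $K(\pi,1)$-conjecture for the affine braid groups}, Comment. Math. Helv. 78 (2003).

\bibitem{Deh} P.\,Dehornoy, \emph{Multifraction reduction II: conjectures for Artin-Tits groups}, arXiv:1606.08995.

\bibitem{Dir} P.\,Dehornoy, with F.\,Digne, E.\,Godelle, D.\,Krammer, and J.\,Michel, \emph{Foundations of Garside Theory}, EMS Tracts in Mathematics 22 (2015).

\bibitem{HaH} T.\,Haettel and J.\,Huang, \emph{New Garside structures and applications to Artin groups}, Duke Math. J. 174 (2025).

\bibitem{HeL} E.\,Heng and A.\,Licata, \emph{Stability conditions on Calabi--Yau categories associated to Coxeter groups}, preprint (2024).

\bibitem{HO1} J.\,Huang and D.\,Osajda, \emph{Metric systolicity and two-dimensional Artin groups}, Math. Ann. 374 (2019).

\bibitem{HO2} J.\,Huang and D.\,Osajda, \emph{Helly meets Garside and Artin}, Invent. Math. 225 (2021).

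\bibitem{HK} R.S.\,Huerfano and M.\,Khovanov, \emph{A category for the adjoint representation}, J. Algebra 246 (2001).

\bibitem{Juh} A.\,Juh\'asz, \emph{On the isoperimetric functions of a class of Artin groups}, arXiv:2507.16770.

\bibitem{Ker} S.P.\,Kerckhoff, \emph{Lines of minima in Teichm\"uller space}, Duke Math. J. 65 (1992).

\bibitem{KS} M.\,Khovanov and P.\,Seidel, \emph{Quivers, Floer cohomology, and braid group actions}, J. Amer. Math. Soc. 15 (2002).

\bibitem{vdL} H.\,van der Lek, \emph{The homotopy type of complex hyperplane complements}, PhD thesis, Nijmegen (1983).

\bibitem{LiQ} A.\,Licata and H.\,Queffelec, \emph{Braid groups of type ADE, Garside monoids, and the categorified root lattice}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).

\bibitem{McS} J.\,McCammond and R.\,Sulway, \emph{Artin groups of Euclidean type}, Invent. Math. 210 (2017).

\bibitem{O1} OpenAI, \emph{Harmonic heights and the Artin $K(\pi,1)$ conjecture}, preprint (September 2026), \texttt{github.com/openai/math}.

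\bibitem{O2} OpenAI, \emph{Parabolic intersections in Artin groups}, preprint (September 2026), same repository.

\bibitem{O3} OpenAI, \emph{An Artin group with no geometric CAT(0) action}, preprint (September 2026), same repository.

\bibitem{PaS} G.\,Paolini and M.\,Salvetti, \emph{Proof of the $K(\pi,1)$ conjecture for affine Artin groups}, Invent. Math. 224 (2021).

\bibitem{Tat} K.\,Tatsuoka, \emph{An isoperimetric inequality for Artin groups of finite type}, Trans. Amer. Math. Soc. 339 (1993).

\bibitem{You} R.\,Young, \emph{The Dehn function of $\mathrm{SL}(n;\mathbb Z)$}, Ann. of Math. 177 (2013).

\end{thebibliography}

\end{document}
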